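\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsfonts}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\p}{\partial}
\newcommand{\tz}{\tilde z}
\newcommand{\tw}{\tilde\omega}
\newcommand{\Ein}{E_{\mathrm{in}}}
\newcommand{\Eout}{E_{\mathrm{out}}}

\begin{document}
\title[Soliton resolution for the $2+1$ dimensional Skyrme model]{Soliton resolution for the $2+1$ dimensional equivariant Skyrme model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $2+1$ dimensional equivariant Skyrme maps of arbitrary finite energy. We prove that they exist globally and that they decompose, continuously in time, into a free wave and finitely many slowly expanding harmonic maps. For all data which do not oscillate at spatial infinity, and for an open dense subset of the energy space, the number of harmonic maps is the absolute value of the topological charge. In particular, such data of charge zero scatter, whatever their size.
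\end{abstract}

\subjclass[2020]{35L71, 35B40, 81T13}
\keywords{Skyrme model, global existence, soliton resolution, scattering.}
\maketitle

\section{Introduction}
Let $U:\R^{2+1}\to\mathbb S^2$ be a map and let $S_{\mu\nu}$ be the pull-back of the round metric. The Skyrme model \cite{Sk}, which for this target is also called the Faddeev model, has the Lagrangian
\[
L\,=\,-\frac12 S^\mu_\mu+\frac{\alpha^2}{4}\left(S^{\mu\nu}S_{\mu\nu}-S^\mu_\mu S^\nu_\nu\right),
\]
where $\alpha>0$ is a length. For $\alpha=0$ its critical points are wave maps, which can blow up by concentrating a harmonic map (\cite{KST}, \cite{RR}). The quartic term is designed to stop this collapse. As in \cite{GdS}, we add no potential and consider maps of co-rotation index $1$, with longitudinal angle $u(t,r)$. Setting
\[
s=\frac{\alpha^2\sin^2u}{r^2},\qquad w=1+s,\qquad h=\sin u\cos u,
\]
the Euler--Lagrange equation and the conserved energy are
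\begin{gather}
\p_t(wu_t)-\frac1r\p_r(rwu_r)\,=\,\frac{\alpha^2h}{r^2}(u_t^2-u_r^2)-\frac{h}{r^2},\label{meq}\\
E\,=\,\int_0^\infty e\,r\,dr,\qquad e=w\,\frac{u_t^2+u_r^2}{2}+\frac{\sin^2u}{2r^2}.\notag
\end{gather}
Finite energy allows us to normalize $u(t,0)=0$ and $u(t,\infty)=n\pi$, where the integer $n$ is the \emph{topological charge}.

Geba and da Silva \cite{GdS} proved that the energy of a smooth solution of \eqref{meq} does not concentrate at a first possible singularity. Small solutions were treated by Lei, Lin, and Zhou \cite{LLZ} and, in critical Besov spaces and with scattering, by Geba, Nakanishi, and Zhang \cite{GNZ}. Using a change of unknown due to Li \cite{Li}, Creek \cite{Cr} obtained large data global regularity in $H^4$. Geba and Grillakis \cite{GG} extended this to $H^\sigma$, $\sigma>3$, which appears to be the best previous large data result. We know of no earlier description of general large solutions as $t\to\infty$.

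Such a description is available for two neighboring problems. For equivariant wave maps, soliton resolution was proved along a sequence of times by C\^ote \cite{Co} and Jia and Kenig \cite{JK}, and for all times by Duyckaerts, Kenig, Martel, and Merle \cite{DKMM} and Jendrej and Lawrie \cite{JL}. For the $3+1$ dimensional Skyrme model, Jeong \cite{Je} recently showed that every finite energy co-rotational solution is global and scatters to the static solution of the same charge. In our setting there is no nonconstant static solution, so the charge has to leave every bounded region.

In this article we prove global well-posedness for \eqref{meq} in the energy space, and we show that every solution resolves into a free wave and expanding copies of the harmonic map $Q(r)=2\arctan r$. We then show that, for data without oscillations at infinity and for generic data, there are exactly $|n|$ copies.

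The first result follows quickly from the change of unknown in \cite{Li}, \cite{Cr}, \cite{GG}. The second rests on a rigidity theorem for solutions without radiation. For $\alpha=0$ this is a variant of the rigidity theorem in \cite{DKMM}; we give a different proof, which covers all $\alpha\ge0$. We also borrow the multiplier $\sin 2u$ from \cite{JK} and, from \cite{DKMM}, the idea of using one good sequence of times to control the energy at all times. The third result exploits the attraction between bubbles of opposite signs, which Rodriguez \cite{Ro} used to exclude pure two-bubble wave maps. See \cite{Sh} and \cite{JYZ} for related nonexistence results. Here we must allow any number of bubbles and nonzero radiation, and we do so with a new multiplier and an iteration of Campanato type.

\section{Preliminaries}
We write $\p_\pm=\p_t\pm\p_r$, $m=wu_tu_r$, and $E(t;a,b)=\int_a^b e(t,r)\,r\,dr$. The space $\HH$ is defined by the norm
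\[
\|(f_0,f_1)\|_\HH^2=\int_0^\infty\Big((\p_rf_0)^2+\frac{f_0^2}{r^2}+f_1^2\Big)\,r\,dr,
\]
and $\HH(\Omega)$ means that we integrate over $\Omega$ only. Division by $r$ identifies $\HH$ with the radial part of $\dot H^1\times L^2(\R^4)$. The symbol $\Box$ stands for the wave operator on $\R^{4+1}$. A \emph{free wave} is a function $u_L$ with data in $\HH$ and $\Box(u_L/r)=0$, that is, a solution of the linearization of \eqref{meq} at $0$.

Let $\EE_n$ be the set of finite energy pairs $(u_0,u_1)$ with $u_0(0)=0$ and $u_0(\infty)=n\pi$. Following \cite{Li} and \cite{Cr}, we put
\[
A=1+\frac{\alpha^2\sin^2\vartheta}{r^2},\qquad \psi=\Psi(r,u)=\int_0^uA^{1/2}\,d\vartheta,\qquad \phi=\frac\psi r,\qquad y=\sqrt r\,\psi .
\]
By Lemma \ref{stat} below, $(u,u_t)\mapsto(\psi,\psi_t)=(\Psi(r,u),\sqrt w\,u_t)$ maps $\EE_n$ bijectively onto $(nQ,0)+\HH$. We give $\EE_n$ the resulting metric. A \emph{finite energy solution} is a distributional solution $u\in H^1_{\rm loc}$ of \eqref{meq} in $\{r>0\}$, with bounded energy and $u(t,0)=0$. We can now state our results.

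\begin{thm}\label{gwp}
For all data in $\EE_n$, equation \eqref{meq} has a unique global finite energy solution. It satisfies $(u,u_t)\in C(\R;\EE_n)$, its energy is conserved, and it depends in a Lipschitz way on the data on bounded time intervals.
\end{thm}

\begin{thm}\label{res}
For every such solution there are a free wave $u_L$, an integer $N\ge0$, signs $\iota_1,\dots,\iota_N$, and continuous functions $\lambda_1,\dots,\lambda_N$ such that, as $t\to\infty$,
\begin{gather*}
\Big\|\Big(u(t)-\sum_{i=1}^N\iota_i\,Q\Big(\frac{\cdot}{\lambda_i(t)}\Big)-u_L(t),\ \p_tu(t)-\p_tu_L(t)\Big)\Big\|_\HH\to0,\\
1\ll\lambda_1(t)\ll\dots\ll\lambda_N(t)\ll t.
\end{gather*}
Here $a\ll b$ means $a/b\to0$. Moreover, the quartic part of the energy tends to $0$, and
\begin{equation}\label{quant}
\sum_{i=1}^N\iota_i=n,\qquad E=2N+\tfrac12\|(u_L,\p_tu_L)\|_\HH^2 .
\end{equation}
\end{thm}

\begin{thm}\label{sign}
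Assume that the data in $\EE_n$ are smooth for $r\geq R_0$, for some $R_0$, and that
\begin{equation}\label{sym}
\sup_{r\ge R_0}\ |(r\p_r)^ku_0|+|(r\p_r)^k(ru_1)|<\infty\qquad\text{for all }k\ge0 .
\end{equation}
Then all the signs $\iota_i$ are equal, so that $N=|n|$. In particular, $u$ scatters if $n=0$. Furthermore, the set of all data for which $N=|n|$ is open and dense in $\EE_n$.
\end{thm}

\begin{rem}
The same statements hold as $t\to-\infty$. Theorem \ref{gwp} contains the result of \cite{GdS}, since it makes $re$ a continuous function of $t$ with values in $L^1(dr)$. By uniqueness, the regular solutions of \cite{Cr} and \cite{GG} are among ours, so Theorem \ref{res} applies to them.
\end{rem}

\begin{rem}
Condition \eqref{sym} involves no smallness, and it holds for all finite energy data which equal $(n\pi,0)$ for large $r$. By \eqref{quant}, $N=|n|$ also holds whenever $E<2|n|+4$. We do not know whether $N=|n|$ for \emph{every} element of $\EE_n$. Our proof uses \eqref{sym} to exclude rough waves arriving from infinity.
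\end{rem}

If $u$ solves \eqref{meq}, then $u(t_0+\mu t,\mu r)$ solves \eqref{meq} with $\alpha/\mu$ in place of $\alpha$ and has the same energy. For this reason, our implicit constants may depend on $E$, but they do not depend on $\alpha$ unless we say so.

\begin{lem}\label{stat}
For $(u,u_t)\in\EE_n$ and $R>0$,
\begin{gather}
|u|+|\psi|+s\sin^2u\lesssim1,\qquad |\psi-u|\lesssim\min(1,\alpha^2/r^2),\label{bd}\\
\int_0^Rs\sin^2u\,\frac{dr}r\le4\int_0^Rsu_r^2\,r\,dr,\qquad \|(\psi,\psi_t)\|_{\HH(r<R)}\le C(E,\alpha,R).\label{hardy}
\end{gather}
The map $(u,u_t)\mapsto(\psi,\psi_t)$ is a bijection from $\EE_n$ onto $(nQ,0)+\HH$. The functions $\sqrt w\,u_t$, $\sqrt w\,u_r$, $r^{-1}\sin u\in L^2(r\,dr)$ depend in a Lipschitz way on $(\psi,\psi_t)$, also in the norms restricted to $r<R$.
\end{lem}

\begin{proof}
As in \cite{GdS}, let $I(u)=\int_0^u|\sin\vartheta|\,d\vartheta$. The Cauchy--Schwarz and Hardy inequalities give
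\begin{equation}\label{I}
|I(u)|\le E(t;0,r),\qquad \alpha|I(u)|\le r\sqrt E,\qquad \int_0^R\frac{\alpha^2I(u)^2}{r^3}\,dr\le\int_0^Rsu_r^2\,r\,dr .
\end{equation}
Thus $u$ is bounded and $u^2\lesssim|I(u)|$. Since $\sin^2u\le2|I(u)|$ and $|\psi-u|\le\alpha|I(u)|/r$, we obtain \eqref{bd}, the first part of \eqref{hardy}, and $\int_0^R\psi^2\,dr/r\le C(E,\alpha,R)$. Next,
\begin{equation}\label{J}
\sqrt w\,u_r=\psi_r+\frac{\psi-J}{r},\qquad J=\int_0^uA^{-1/2}\,d\vartheta .
\end{equation}
For fixed $r$, both $\psi-J$ and $\sin u$ are $1$-Lipschitz functions of $\psi$ vanishing at $0$. This gives the rest of \eqref{hardy} and the Lipschitz dependence. For large $r$, we have $|\psi-u|+|\psi-J|=O(r^{-2})$ and $|u-n\pi|\approx|\sin u|$, and the bijectivity follows.
\end{proof}

The next computation is essentially the one in \cite{Cr} and \cite{GG}.

\begin{prop}\label{semi}
For $r>0$, equation \eqref{meq} is equivalent to each of the equations
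\begin{equation}\label{phi}
\Box\phi=F,\qquad\qquad \p_-\p_+y=f:=r^{-3/2}\Big(r^3F-\frac34\psi\Big),
\end{equation}
where
\begin{equation}\label{F}
r^3F=\int_0^u(A+1)A^{-3/2}\sin^2\vartheta\,d\vartheta=u-h+O\big(\min(1,\alpha^2/r^2)\big).
\end{equation}
In particular $|f|\lesssim r^{-3/2}$. As a function of $(r,\phi)$, $F$ satisfies $F(r,0)=0$ and
\begin{equation}\label{q}
0\le\p_\phi F=q:=\frac{w+1}{w^2}\,\frac{\sin^2u}{r^2}\le\min\Big(\frac1{\alpha^2},\frac{2\sin^2u}{r^2}\Big).
\end{equation}
\end{prop}

\begin{proof}
For any smooth $u$, the difference of the two sides of \eqref{meq} is
\[
\sqrt w\,\Big(\psi_{tt}-\psi_{rr}-\frac{\psi_r}r+\frac{w^{-1/2}h+((r\p_r)^2\Psi)(r,u)}{r^2}\Big).
\]
We have $(r\p_r)^2A^{1/2}=A^{1/2}-A^{-3/2}$ and
\[
\p_\vartheta(A^{-1/2}\sin\vartheta\cos\vartheta)=A^{-3/2}\big(1-(A+1)\sin^2\vartheta\big),
\]
so this difference equals $r\sqrt w\,(\Box\phi-F)$. The computation is valid for weak solutions, because compactly supported functions in $H^1\cap L^\infty$ are admissible test functions. The bounds follow from the formulas and \eqref{bd}.
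\end{proof}

We also need the following identities, which are of the same kind as those in \cite{GdS}.

\begin{prop}
Let $\mathfrak h=\frac12\big(r^2w(u_t^2+u_r^2)-\sin^2u\big)$ and let $\zeta=\zeta(r,u)$ be smooth. For $r>0$, every bounded $H^1_{\rm loc}$ solution of \eqref{meq} satisfies
\begin{align}
\p_t(re)-\p_r(rm)&=0,\label{en}\\
\p_t(r^2m)-\p_r\mathfrak h&=-r(u_t^2+su_r^2),\label{vir}\\
\p_t(rw\zeta u_t)-\p_r(rw\zeta u_r)&=r\Big(w\zeta_u+\frac{\alpha^2h\zeta}{r^2}\Big)(u_t^2-u_r^2)-rw\zeta_ru_r-\frac{h\zeta}r .\label{lag}
\end{align}
\end{prop}

\begin{proof}
We multiply \eqref{meq} by $ru_t$, $r^2u_r$, and $r\zeta$. To justify this, we mollify $y$ in $(t,r)$. By Proposition \ref{semi}, the corresponding functions $u$ solve \eqref{meq} up to errors which tend to $0$ in $L^2_{\rm loc}$.
\end{proof}

An identity $\p_ta-\p_rb=c$ can be integrated from $r=0$ without a boundary term if $a$, $c$, and $b/r$ are integrable near the axis. By \eqref{hardy}, this will be so whenever we use \eqref{vir} or \eqref{lag} for a finite energy solution.

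\begin{proof}[Proof of Theorem \ref{gwp}]
We write $\phi=nQ/r+\tilde\phi$. By \eqref{q} and Hardy's inequality, the map
\[
\tilde\phi\mapsto F(r,nQ/r+\tilde\phi)+\Delta(nQ/r)
\]
is globally Lipschitz from $\dot H^1(\R^4)$ to $L^2(\R^4)$; its value at $0$ is $O((1+r)^{-3})$. Picard iteration gives a global solution and the Lipschitz dependence.

For any finite energy solution, \eqref{hardy} shows that $(\phi,\phi_t)$ is bounded in $H^1_{\rm loc}\times L^2_{\rm loc}(\R^4)$. Hence $\Box\phi=F$ holds across the axis, and uniqueness follows from \eqref{q} and the energy inequality in cones. Finally, mollifying $\phi$ in $\R^{4+1}$ and using Lemma \ref{stat}, we see that \eqref{en} has no flux through the axis. So the energy is conserved.
\end{proof}

Since $|m|\le e$, identity \eqref{en} also gives
\begin{equation}\label{ext}
E(t;R+|t|,\infty)\le E(0;R,\infty).
\end{equation}
This only uses the equation for $r>0$. Our last preliminary fact introduces the radiation fields.

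\begin{prop}
For each finite energy solution there are $g_\pm\in L^2(\R)$ such that
\begin{equation}\label{rad}
\p_\mp y(t,r)=g_\pm(t\mp r)\mp\int_0^\infty f(t\pm\tau,r+\tau)\,d\tau .
\end{equation}
The integrals are $O(r^{-1/2})$.
\end{prop}

\begin{proof}
We integrate \eqref{phi} along the characteristics, using $|f|\lesssim r^{-3/2}$. By \eqref{J}, $g_\pm(t\mp r)=\sqrt{rw}\,\p_\mp u+O(r^{-1/2})$. Letting $r\to\infty$ with $t\mp r$ in a bounded interval, we get $\|g_\pm\|_{L^2}^2\lesssim E$.
\end{proof}

\section{Main argument}
We first show that all the limits of rescalings of $u$ at late times are static. This determines the behavior near the origin and near the light cone, and it produces the bubbles. A multiplier argument then removes the energy between the bubbles and proves Theorem \ref{res}. The last four subsections prove Theorem \ref{sign}.

\subsection{Solutions without radiation}
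\begin{prop}\label{liou}
Let $\alpha\ge0$ and let $U\in C^1(\R\times(0,\infty))$ have energy at most $E$ at each time. Assume that $U$ and $\Psi(r,U)$ are bounded and that $Y=\sqrt r\,\Psi(r,U)$ satisfies \eqref{rad} with $g_\pm=0$. Then either $U$ is a constant in $\pi\Z$, or $\alpha=0$ and $U=\ell\pi\pm Q(r/\lambda)$ with $\ell\in\Z$, $\lambda>0$.
\end{prop}

\begin{proof}
By \eqref{rad}, $U$ solves \eqref{meq} for $r>0$ and $P=\sqrt r\,Y_t$ is bounded. Also $\int P^2\,dr/r\le2E$ at each time. Let $\Gamma(t,r)=\{(t',r'):r'>r+|t'-t|\}$. Adding the two equations \eqref{rad} gives $Y_t=-\frac12\iint_{\Gamma(t,r)}\p_tf$. Since $\p_tf=-(\frac34-r^2q)r^{-2}Y_t$, this reads
\begin{equation}\label{mean}
P(t,r)=\iint_{\Gamma(t,r)}\mathsf K\,b\,P\,dt'dr',\qquad \mathsf K=\frac38\,r^{1/2}(r')^{-5/2},\qquad b=1-\frac43(r')^2q .
\end{equation}
The kernel $\mathsf K$ has integral exactly $1$ over $\Gamma(t,r)$. By \eqref{q}, $|b|\le5/3$ everywhere, and $|b|\le1$ where $\sin^2U\le3/4$.

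Since $\sin^2U(t,r)\le2E(t;r,\infty)$, it follows from \eqref{ext} that $|b|\le1$ on $\Gamma(0,R)$ for large $R$. Let $M$ be the supremum of $|P|$ on this set, and let $(t,r)$ belong to it. Then \eqref{mean} implies
\[
\iint_{\Gamma(t,r)}\mathsf K\,(M-|P|)\le M-|P(t,r)| .
\]
We keep only the box $|t'-t|<r$, $2r<r'<Lr$, on which $1/r'\le\frac83L^{3/2}r\,\mathsf K$. The Cauchy--Schwarz inequality then yields
\[
M\log\frac L2\le\Big(2E\log\frac L2\Big)^{1/2}+\frac43L^{3/2}\big(M-|P(t,r)|\big).
\]
Letting $|P(t,r)|\to M$ and then $L\to\infty$, we find $M=0$.

Next, suppose that $P=0$ on $\Gamma(0,2R)$ for some $R>0$. For $(t,r)\in\Gamma(0,R)$, the integral of $\mathsf K$ over $\Gamma(t,r)\setminus\Gamma(0,2R)$ is at most $R/(2r)\le1/2$. By \eqref{mean}, $\sup_{\Gamma(0,R)}|P|\le\frac56\sup_{\Gamma(0,R)}|P|$, so $P=0$ on $\Gamma(0,R)$. Iterating, we get $P(0,\cdot)=0$. The same holds at every time, so $U=U(r)$.

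Now \eqref{vir} gives $\mathfrak h'=rsU_r^2\ge0$, while $\int|\mathfrak h|\,dr/r\le E$. Hence $\mathfrak h=0$ and $sU_r^2=0$. For $\alpha>0$, this forces $U_r=\sin U=0$. For $\alpha=0$, it gives $rU_r=\pm\sin U$ and the stated solutions.
\end{proof}

From now on $u$ is a fixed solution given by Theorem \ref{gwp}.

\begin{prop}\label{comp}
Let $t_j\to\infty$, $\mu_j\ge1$, and $u_j(t,r)=u(t_j+\mu_jt,\mu_jr)$. Along a subsequence, $u_j$ converges locally uniformly on $\R\times(0,\infty)$ to a function $U(r)$ as in Proposition \ref{liou}, with the parameter $\lim\alpha/\mu_j$. Also, locally uniformly,
\begin{equation}\label{conv}
\p_\mp y_j-g_{\pm,j}(t\mp r)\to\mp Y_r,\qquad\text{where } g_{\pm,j}(\xi)=\mu_j^{1/2}g_\pm(t_j+\mu_j\xi).
\end{equation}
If $\mu_j/t_j\to0$, then $(u_j,\p_tu_j)(t)\to(U,0)$ in $H^1_{\rm loc}\times L^2_{\rm loc}(0,\infty)$, locally uniformly in $t$.
\end{prop}

\begin{proof}
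The functions $y_j$ satisfy \eqref{rad} with the fields $g_{\pm,j}$. These are bounded in $L^2$ and tend to $0$ in $L^1_{\rm loc}$, and they tend to $0$ in $L^2_{\rm loc}$ if $\mu_j/t_j\to0$. Hence the $y_j$ are locally bounded and equicontinuous, and along a subsequence $y_j\to Y$ and $u_j\to U$ locally uniformly. Because $|f|\lesssim r^{-3/2}$, the integrals in \eqref{rad} also converge locally uniformly. So $Y$ is $C^1$ and satisfies \eqref{rad} with $g_\pm=0$. The bounds \eqref{bd} pass to the limit, and so does the energy bound, by weak lower semicontinuity. Proposition \ref{liou} applies, and the remaining claims follow from \eqref{rad} and \eqref{J}.
\end{proof}

\subsection{Behavior near the origin}
We claim that, for each $R>0$,
\begin{equation}\label{orig}
\lim_{t\to\infty}\Big(E(t;0,R)+\sup_{r\le R}|u(t,r)|\Big)=0 .
\end{equation}
We apply Proposition \ref{comp} with $\mu_j=1$. The limit $U$ is a constant in $\pi\Z$, and it is $0$ because $\Psi(r,U)$ is bounded as $r\to0$. Let $\Phi_j=\chi(r)\phi(t_j+t,r)$, where $\chi$ is a smooth cutoff equal to $1$ on $[0,R]$. By \eqref{hardy}, $\Phi_j$ has bounded energy in $\R^4$. Since $|F|\le\alpha^{-2}|\phi|$ and $|\phi|\lesssim1/r$, we have $\Box\Phi_j\to0$ in $L^2(\R^4)$, locally uniformly in $t$. Thus the energy of $\Phi_j$ is constant on $[0,T]$ up to $o(1)$. Integrating over $[0,T]$ the identity
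\[
\frac d{dt}\int_{\R^4}\Phi_t\Big(r\Phi_r+\frac32\Phi\Big)=-\frac12\int_{\R^4}|\nabla_{t,x}\Phi|^2+\int_{\R^4}\Box\Phi\,\Big(r\Phi_r+\frac32\Phi\Big),
\]
we obtain $\limsup_j\|\nabla_{t,x}\Phi_j(0)\|_{L^2}^2\le C(E,\alpha,R)/T$. As $T$ is arbitrary, \eqref{orig} follows from Lemma \ref{stat} and \eqref{I}.

Since $s\le\alpha^2/R^2$ for $r\geq R$, we deduce that the quartic energy decays:
\begin{equation}\label{quart}
\lim_{t\to\infty}\int_0^\infty s(u_t^2+u_r^2)\,r\,dr=0 .
\end{equation}

\subsection{Behavior near the cone}
Now we take $\mu_j=t_j$. Since $u_j(-1,r)=u_0(t_jr)\to n\pi$, the static limit is $U=n\pi$. So \eqref{conv} says that $\sqrt r\,\p_\mp\psi_j-g_{\pm,j}(t\mp r)\to0$ locally uniformly. We use this at $t=0$, together with \eqref{J} and $\|g_{-,j}\|_{L^2(0,\infty)}\to0$. We also have $E(t;2t,\infty)\to0$ by \eqref{ext}. With $g=g_+/2$, it follows that for each $\delta>0$
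\begin{equation}\label{cone}
\lim_{t\to\infty}\int_{\delta t}^\infty\Big(|\sqrt r\,u_t-g(t-r)|^2+|\sqrt r\,u_r+g(t-r)|^2+\frac{(u-n\pi)^2}r\Big)dr=0 .
\end{equation}
In particular, $u\to n\pi$ uniformly for $r\ge\delta t$, and
\begin{equation}\label{self}
E(t;\delta t,t/2)\to0,\qquad E(t;0,t/2)\to E_*:=E-\|g\|_{L^2}^2 .
\end{equation}

We recall the radial case of \cite[Theorem 2.1]{DKM}: for every $g\in L^2(\R)$ there is a free wave $u_L$ with $\|(u_L,\p_tu_L)\|_\HH^2=2\|g\|_{L^2}^2$ such that
\[
\lim_{t\to\infty}\int_0^\infty\Big(|\sqrt r\,\p_tu_L-g(t-r)|^2+|\sqrt r\,\p_ru_L+g(t-r)|^2+\frac{u_L^2}r\Big)dr=0 .
\]
For this $u_L$, \eqref{cone} gives
\begin{equation}\label{uL}
\|(u-n\pi-u_L,u_t-\p_tu_L)\|_{\HH(r>t/2)}+\|(u_L,\p_tu_L)\|_{\HH(r<t/2)}\to0 .
\end{equation}

\subsection{Extraction of the bubbles}
Let $t_j\to\infty$. We call $(\mu_j)$ a \emph{bubble scale} if $u(t_j,\mu_j\,\cdot)$ converges locally uniformly to some $\ell\pi\pm Q$. By \eqref{orig} and \eqref{cone}, this forces $1\ll\mu_j\ll t_j$. Each bubble carries the energy $\int\sin^2Q\,dr/r=2$. So, after passing to a subsequence, there is a family of bubble scales $\mu_{1,j}\ll\dots\ll\mu_{N,j}$ which cannot be enlarged along any further subsequence. If $L_j\to\infty$ slowly enough, Proposition \ref{comp} gives convergence to the bubbles in $\HH([\mu_{i,j}/L_j,L_j\mu_{i,j}])$.

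Let $\Omega_j$ be the complement of these intervals in $(0,t_j/2)$. Then
\begin{equation}\label{neck}
\sup_{\Omega_j}|\sin u(t_j,\cdot)|\to0 .
\end{equation}
Indeed, points $r_j\in\Omega_j$ with $|\sin u(t_j,r_j)|\ge\delta$ would tend to infinity by \eqref{orig}, and Proposition \ref{comp} would produce a new bubble scale comparable to $r_j$. Thus $u$ is close to a single multiple of $\pi$ on each component of $\Omega_j$. Consequently the $i$-th bubble is $(\iota_1+\dots+\iota_{i-1})\pi+\iota_iQ$ for some signs $\iota_i$ with sum $n$.

To see that these objects do not depend on the sequence, we use the continuous function
\[
\nu(t,R)=\frac34\int_0^R\sin^4u\,\frac{dr}r,\qquad 0<R\le\infty .
\]
By \eqref{neck} and \eqref{cone}, only the bubbles contribute in the limit, and each contributes $1$. So all the limit points of $\nu(t,\infty)$ are integers, and therefore $\nu(t,\infty)$ converges to a fixed $N$. We define $\lambda_i(t)$ by $\nu(t,\lambda_i(t))=i-\frac12$. As $\sin Q(r)=\sin Q(1/r)$, any such choice satisfies $\lambda_i(t_j)/\mu_{i,j}\to1$. Hence $|\sin u(t,\lambda_i(t))|\to1$, which shows that $\lambda_i(t)$ is unique and continuous for large $t$. The continuous function $u(t,\lambda_i(t))$ must then converge to one point of $\frac\pi2+\pi\Z$, and these $N$ limits determine the signs.

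\subsection{Decay of the energy between the bubbles}
By \eqref{self}, the energy in $\Omega_j$ tends to $E_*-2N$. Consider
\[
B(t)=\int_0^{t/2}\Big(u_t^2+\cos2u\;u_r^2+\frac{h^2}{r^2}\Big)r\,dr .
\]
A bubble contributes $\int_0^\pi(3\cos^2\vartheta-1)\sin\vartheta\,d\vartheta=0$ to this integral. On $\Omega_j$ we use \eqref{neck} and \eqref{quart}. It follows that $B(t)\to2(E_*-2N)$.

Let $\chi$ be a cutoff equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. We multiply \eqref{vir}, and \eqref{lag} with $\zeta=h$, by $\chi(r/T)$ and integrate over $T\le t\le2T$. By \eqref{self}, the terms containing $\chi'$ are $o(T)$. By \eqref{hardy} and \eqref{self}, the terms at $t=T$ and $t=2T$ are
\[
O\Big(\alpha+\int_0^{T/2}r\,e\,r\,dr\Big)=o(T).
\]
Thus \eqref{vir} shows that the time average of $\int\chi u_t^2\,r\,dr$ tends to $0$. The right-hand side of \eqref{lag} is $r(w\cos2u+s\cos^2u)(u_t^2-u_r^2)-h^2/r$, so \eqref{quart} and \eqref{self} now give $T^{-1}\int_T^{2T}B\,dt\to0$.

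Therefore $E_*=2N$, which proves \eqref{quant}, and the energy in $\Omega_j$ tends to $0$ along \emph{every} sequence as above. On each component of $\Omega_j$ we have $|u-\ell\pi|\lesssim|\sin u|$ for the relevant $\ell$. Together with the convergence to the bubbles and \eqref{uL}, this gives the decomposition in $\HH$ and finishes the proof of Theorem \ref{res}.

\subsection{Two consecutive bubbles of opposite signs}
We now assume \eqref{sym}, with $R_0\geq\alpha$, and allow constants to depend on the bounds in \eqref{sym}. This hypothesis enters only through the next lemma, whose estimates for $u$ and $\psi$ are scale invariant.

\begin{lem}\label{inc}
We have $|g_-(\eta)|\lesssim\eta^{-1/2}$ for $\eta\ge R_0$. For $t\ge R_0$,
\[
|r\p_+u|\lesssim1\quad(r>0),\qquad |(r\p_+)^k\psi|+|(r\p_+)^ku|\lesssim_k1\quad(r\ge\alpha,\ k\ge0).
\]
\end{lem}

\begin{proof}
For $t\ge0$ and $t+r\ge R_0$, we have
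\[
\p_+^ky(t,r)=b_k(t+r)+\int_0^t(\p_+^{k-1}f)(t-\tau,r+\tau)\,d\tau
\]
with $k=1$, where $b_1=\p_+y(0,\cdot)$ is a symbol of order $-1/2$. With \eqref{rad} and \eqref{J}, this gives the first two bounds. For $r\ge\alpha$, both $u$ and $r^{3/2}f$ are smooth functions of $(\alpha^2/r^2,\psi)$. Applying $\p_+$ repeatedly, we obtain the formula for all $k$, with $b_{k+1}=2b_k'+(\p_+^{k-1}f)(0,\cdot)$. By induction, $b_k$ is a symbol of order $1/2-k$ and $|\p_+^ky|\lesssim_k r^{1/2-k}$.
\end{proof}

Suppose that the signs are not all equal. Replacing $u$ by $-u$ if necessary, we have
\[
\iota_1=\dots=\iota_K=1,\qquad\iota_{K+1}=-1
\]
for some $K\ge1$. We choose a large time $t_*$ and replace $u$ by $u(t_*+\mu t,\mu r)$, where $\mu=\lambda_{K+1}(t_*)$. We keep the letter $\alpha$ for the new parameter, which is small but \emph{positive}. We will reach a contradiction by showing that $\alpha=0$.

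Let $S=S(u)$ be equal to $\sin u$ for $u\le0$, to $|\sin u|$ for $0\le u\le K\pi$, and to $-\sin(u-K\pi)$ for $u\ge K\pi$. For $c\in[-5,-3]$ we set
\[
z=u-K\pi,\quad p=ru_t,\quad v=ru_r,\quad\omega=v-S,\quad \tz=z-\frac{cr}2,\quad\tw=\omega-cr .
\]
The Bogomolny quantity $\omega$ vanishes on the first $K$ bubbles, and the next bubble has $z\approx-2r$ and $\omega\approx-4r$ for small $r$. Note that $z+S$ and $z-h$ have the sign of $z$, that $|z+S|\lesssim|z|^3\approx|z-h|$, and that
\begin{equation}\label{rz}
\p_r(r\tz)=\tw+(z+S).
\end{equation}
We measure the \emph{excess} by
\[
D(t;\rho,c)=\int_0^\rho\big(p^2+\tw^2+s(p^2+v^2)\big)\frac{dr}r+\int_0^\rho|z|^3\,dr,
\]
and we say that $H(\rho,c)$ holds if $\rho^{-1}\int_{-\rho}^\rho D(t;\rho,c)\,dt\le\rho^3$.

\begin{lem}\label{base}
Let $\delta>0$. If $\rho_0$ is small enough and then $t_*$ is large enough, $H(\rho_0,-4)$ holds and, for $|t|\le\rho_0$ and $r\le\rho_0$,
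\begin{equation}\label{small}
z\le\delta,\qquad|S\,(p+\omega)|\le\delta,\qquad |u|\le\delta\ \text{ if }r\le\alpha/\delta .
\end{equation}
\end{lem}

\begin{proof}
By Proposition \ref{comp}, the rescaled solution converges to $K\pi-Q$ as $t_*\to\infty$, locally uniformly in $(t,r)$. So, at each time $|t|\le1$, one of the rescaled $\lambda_i$ is close to $1$. By continuity and the separation of scales, it is always $\lambda_{K+1}$.

Theorem \ref{res} now gives $z\le\delta$. It also shows that $D(t;\rho_0,-4)$ converges, uniformly for $|t|\leq1$, to its value at $K\pi-Q$. For this function $\omega=-4r/(1+r^2)$, so the limit is $O(\rho_0^4)$, and $H(\rho_0,-4)$ follows. The last bound in \eqref{small} is \eqref{orig}.

Finally, $p+\omega=r\p_+u-S$ is bounded by Lemma \ref{inc}. So the second bound can fail only where $|S|\gtrsim\delta$. For small $\rho_0$, this means that $r$ is comparable to one of $\lambda_1,\dots,\lambda_K$. At these scales $g_{-,j}\to0$ locally uniformly, by Lemma \ref{inc}. Then \eqref{conv} shows that $r\p_+u-S$ tends to $rU_r-|\sin U|$, which is $0$ because the bubble $U$ is increasing.
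\end{proof}

The last bound in \eqref{small} gives
\begin{equation}\label{lower}
\int_0^\rho|z|^3\,dr\ge\min(\rho,\alpha/\delta).
\end{equation}
Hence, for $\rho\le\rho_0$,
\begin{equation}\label{alpha}
H(\rho,c)\quad\Longrightarrow\quad\alpha\le\delta\rho^3 .
\end{equation}
Our goal is to propagate $H$ to arbitrarily small scales. We fix
\[
\varepsilon=\frac1{25},\qquad\kappa=\frac\varepsilon8,\qquad\theta=\rho^\varepsilon,\qquad\sigma=\theta\rho,\qquad T=\sigma\rho^{-\kappa},
\]
and define
\[
\Ein(t;c)=\int_\sigma^{2\sigma}\big((p+\tw)^2+\tz^2\big)\frac{dr}r,\qquad\Eout(t;c)=\int_\sigma^{2\sigma}(p-\tw)^2\,\frac{dr}r .
\]

\subsection{Control of the excess by the incoming waves}
\begin{prop}\label{cacc}
If $\delta$ and then $\rho_0$ are small enough, $\rho\le\rho_0$, $\alpha\le\delta\rho^3$, and $c\in[-5,-3]$, then
\[
\frac1\sigma\int_{-\sigma}^\sigma D(t;\sigma,c)\,dt\lesssim\rho^{-\kappa}\Big(\frac1T\int_{-T}^T\Ein(t;c)\,dt+\rho^{7/2}\Big).
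\]
\end{prop}

\begin{proof}
Let $X(t)=D(t;\sigma,c)+\Ein+\Eout+\rho^{7/2}$. On $[\sigma,2\sigma]$ we have $s\le\rho^{7/2}$ and $|z|^3\lesssim\tz^2+r^3$. Hence $D(t;2\sigma,c)\lesssim X\lesssim1$. Let $\chi(r)$ be equal to $1$ on $[0,\sigma]$, linear on $[\sigma,2\sigma]$, and $0$ afterwards. Let $\Theta(t)=(1-|t|/T)_+^k$, with $k\geq7/\kappa$ fixed.

\emph{Step 1: bounds at a fixed time.} Since $c<0$, \eqref{small} gives $z+S\lesssim z_+^3\le\delta^2\tz_+$. Integrating \eqref{rz} from $0$, we find that $\sup_{r\le2\sigma}\tz_+\lesssim X^{1/2}+\delta^2\sup_{r\le2\sigma}\tz_+$. So
\begin{equation}\label{zplus}
z_+\le\tz_+\lesssim X^{1/2}\qquad(r\le2\sigma).
\end{equation}
Next we integrate \eqref{rz} inwards from a point of $[\sigma,2\sigma]$ where $\tz^2\lesssim\Ein$. This gives $r\tz\gtrsim-\sigma X^{1/2}$ for $r\le\sigma$. Thus $|\tz|\lesssim\min(1,\sigma X^{1/2}/r)$ there, and
\begin{equation}\label{zL2}
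\int_0^{2\sigma}\tz^2\,r\,dr\lesssim\sigma^2|\log\rho|\,X .
\end{equation}

\emph{Step 2: the outgoing waves.} We combine \eqref{en} with the relations $\p_t(Su_r)=\p_r(Su_t)$ and $\p_t(\omega+z+S)=\p_rp$. The result is
\[
\p_t\Big(\frac{p^2+\tw^2+s(p^2+v^2)}{2r}-c(z+S)\Big)=\p_r\Big(\frac{p\tw+spv}r\Big).
\]
There is no flux through the axis, because $Su_t$ and $p$ are time derivatives of functions vanishing there. We integrate against $\Theta\chi$ and use $4p\tw=(p+\tw)^2-(p-\tw)^2$ to obtain
\begin{equation}\label{out}
\int\Theta\,\Eout\,dt\lesssim\int\Theta\,(\Ein+\rho^{7/2})\,dt+\sigma\int|\Theta'|X\,dt .
\end{equation}

\emph{Step 3: a coercive identity.} Let $\gamma=\int_{K\pi}^uS(\vartheta)\,d\vartheta=O(z^2)$ and let $M$ be a large constant. We use the multiplier
\[
\zeta=(M+\gamma)\,v+h\,\frac{1-s}{1+s}-(M+1)\frac{cr}2
\]
and treat its three terms in turn. In this step the constants are independent of $M$.

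First, \eqref{vir} gives
\begin{multline*}
\p_t\big((M+\gamma)r^2m\big)-\p_r\big((M+\gamma)\mathfrak h\big)\\
=\frac1r\Big\{-(M+\gamma)(p^2+sv^2)+\frac{Sv}2\big(w(p^2-v^2)+S^2\big)\Big\}.
\end{multline*}
The mollification argument still applies, because $p+v=r\p_+u$ is bounded. This bound and $sS^2\lesssim1$ also give $|sSv(p^2-v^2)|\lesssim p^2+sv^2$.

Second, \eqref{lag} with the multiplier $h(1-s)/(1+s)$ gives
\begin{multline*}
\p_t\big((1-s)hp\big)-\p_r\big((1-s)hv\big)\\
=\frac1r\Big\{\cos2u\,(p^2-v^2)-h^2-s(\cos2u+\cos^2u)p^2+O(p^2+sv^2+s\sin^2u)\Big\}.
\end{multline*}
Where $s>1$, we have $r<\alpha$ and hence $|u|\le\delta$. So $-s(\cos2u+\cos^2u)p^2\le-sp^2+Cp^2$ everywhere.

Third, \eqref{lag} with the multiplier $r$ gives
\[
\p_t(rwp)-\p_r\big(r(wv-z)\big)=z-h+\mathcal R,\qquad\mathcal R=\alpha^2h(u_t^2-u_r^2)-sv,
\]
and $\int|\mathcal R|\,dr\lesssim\alpha$ by the Cauchy--Schwarz inequality.

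We add these three identities, the last one with the factor $-(M+1)c/2$. The key point is the algebraic relation
\begin{multline*}
\frac{Sv}2(p^2-v^2+S^2)+\cos2u\,(p^2-v^2)-h^2\\
=-\Big(1-\frac{S^2}2\Big)\omega^2+\frac{S\omega}2(p^2-\omega^2)+\Big(\cos2u+\frac{S^2}2\Big)p^2-r\p_r(hS),
\end{multline*}
which follows from $v=\omega+S$, $h^2=S^2-S^4$, and $(hS)'=2S-3S^3$. We also write
\[
-\frac{\omega^2}r=-\frac{\tw^2}r-\p_r\Big(2crz-\frac{c^2r^2}2\Big)+2c(z+S).
\]
Moving the exact derivatives to the left, we arrive at $\p_t(w\zeta p)-\p_r\mathcal F=\mathcal B$, where
\begin{align*}
\mathcal F&=(M+\gamma)\mathfrak h+h\omega-shv-(M+1)\frac{cr}2(wv-z)-2crz+\frac{c^2r^2}2,\\
\mathcal B&\le\frac1r\Big\{-\tw^2+\frac{S^2\omega^2}2+\frac{S\omega}2(p^2-\omega^2)-sp^2-(M-C)(p^2+sv^2)+Cs\sin^2u\Big\}\\
&\qquad-(M+1)\frac c2(z-h+\mathcal R)+2c(z+S).
\end{align*}

\emph{Step 4: the sign of $\mathcal B$.} We have $\frac12S^2\omega^2\le\frac34\tw^2+Cz^2r^2$. Using \eqref{small} and $|p+\omega|\lesssim|p|+|\tw|+r$, we get, for small $\delta$,
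\[
|S\omega(p^2-\omega^2)|\lesssim|S(p+\omega)|\,(p^2+\tw^2+r^2),\qquad
\tfrac12|S\omega(p^2-\omega^2)|\le\tfrac18\tw^2+C(p^2+|z|r^3+r^4).
\]
Also $z^2r^2+|z|r^3\lesssim r|z|^3+r^4$. The opposite sign of the outer bubble is used in the next bound: since $c<0$,
\[
-\frac c2(z-h)\le-C^{-1}|z|^3+Cz_+^3 .
\]
Hence, for large $M$,
\[
\mathcal B\le-\frac{\tw^2+p^2+sp^2}{8r}-\frac{Msv^2}{2r}+\frac{Cs\sin^2u}r-2|z|^3+CM(z_+^3+r^3+|\mathcal R|).
\]
We fix $M$ so that, on $[0,\sigma]$, the term $Cs\sin^2u/r$ is absorbed by means of \eqref{hardy}. We then take $\delta$ so small that $CM\int|\mathcal R|\,dr\le\int_0^\sigma|z|^3\,dr$, which is possible by \eqref{lower}. With \eqref{zplus}, this yields
\begin{equation}\label{bulk}
\int\chi\,\mathcal B\,dr\le-\frac18D(t;\sigma,c)+C(\rho^{7/2}+\sigma X).
\end{equation}

\emph{Step 5: the remaining terms.} If we drop $\gamma$ and $s$ and replace $S$ by $-z$ and $h$ by $z$, then $\mathcal F$ becomes exactly
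\[
\frac M2\big(p^2+(\tw-\tz)^2-\tz^2\big)+\tz\,\tw .
\]
The errors are $O(p^2+\tw^2+z^4+r^4+s(1+p^2+v^2))$, and $z^4\lesssim\tz^2+r^4$. Therefore
\begin{equation}\label{flux}
\frac1\sigma\int_\sigma^{2\sigma}|\mathcal F|\,dr\lesssim\Ein+\Eout+\rho^{7/2}.
\end{equation}
Since $v=\tw+cr+S$, we have the two bounds
\[
|\zeta|\lesssim|\tw|+|\tz|+r^2+\min(1,s)|\sin u|,\qquad|\zeta|\lesssim|v|+|\sin u|+r .
\]
We use the first for $\zeta^2$ and the second for $s\zeta^2$. By \eqref{zL2} and \eqref{hardy}, it follows that $\int_0^{2\sigma}w\zeta^2\,r\,dr\lesssim\sigma^2|\log\rho|X$. Hence
\begin{equation}\label{dens}
\int\chi\,w|\zeta p|\,dr\lesssim\sigma|\log\rho|\,X .
\end{equation}

We integrate the identity of Step 3 against $\Theta\chi$ and use \eqref{out}--\eqref{dens}. After absorbing the term $\sigma X$, we obtain
\[
\int\Theta X\,dt\lesssim\int\Theta\,(\Ein+\rho^{7/2})\,dt+\sigma|\log\rho|\int|\Theta'|X\,dt .
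\]
For small $\rho$ we have $\sigma|\log\rho|\,|\Theta'|\le\rho^{\kappa/2}\Theta^{1-1/k}$. By Young's inequality and $X\lesssim1$, the last term is absorbed up to $O(T\rho^{7/2})$. Since $\Theta\ge1/2$ on $[-\sigma,\sigma]$, the proposition follows.
\end{proof}

\subsection{Decay of the incoming waves}
\begin{prop}\label{lin}
If $\rho_0$ is small enough, $\rho\le\rho_0$, $|c+4|\le1/2$, and $H(\rho,c)$ holds, then there is $c'$ with $|c'-c|\le\rho^{1/4}$ such that
\[
\frac1T\int_{-T}^T\Ein(t;c')\,dt\lesssim\theta^4\rho^{3-6\kappa}.
\]
\end{prop}

\begin{proof}
In this proof $(t,r)$ are measured in units of $\rho$. On the cylinder $\{|t|<1,\ |x|<1\}$ in $\R^{4+1}$, consider the radial function
\[
V(t,r)=\frac{\psi(\rho t,\rho r)-K\pi-c\rho r/2}r .
\]
Since $\Box(1/r)=r^{-3}$, formula \eqref{F} gives $r^3\Box V=z-h+O(\min(1,\alpha^2/(\rho r)^2))$. By \eqref{rz}, $|\tz|\lesssim D^{1/2}+D/(\rho r)$, where $D=D(\rho t;\rho,c)$. So $H(\rho,c)$, \eqref{bd}, and \eqref{alpha} imply that, on the cylinder,
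\begin{equation}\label{L1}
\|\Box V\|_{L^1}\lesssim\rho^2,\qquad\|V/r\|_{L^1}\lesssim\rho^{3/2}.
\end{equation}

We will use the standard inequality
\begin{equation}\label{LK}
\|\varphi^{(j)}\|_{L^a}\lesssim\eta^{-j}\|\varphi\|_{L^a}+\eta^{k-j}\|\varphi^{(k)}\|_{L^a},\qquad j<k,\quad a=1,2,
\end{equation}
valid on intervals of length at least $\eta$. By Lemma \ref{inc}, all the derivatives $\p_+^kV$ are bounded for $r\ge1/16$. Applying \eqref{LK} along outgoing rays, with $\eta=\rho^{\kappa/4}$ and $k$ large, we get
\begin{equation}\label{dV}
\|\p_+^jV\|_{L^1(|t|\le3/4,\ 1/16\le r\le1/2)}\lesssim\rho^{3/2-\kappa},\qquad j\le4 .
\end{equation}

Let $\chi_0=\chi_0(t-r)$ be smooth, equal to $0$ for $t-r\le-3/4$ and to $1$ for $t-r\ge-1/2$. Let $\mathsf E$ be the forward fundamental solution of $\Box$, which for $t>0$ is a multiple of the distribution $(t^2-|x|^2)_+^{-3/2}$. In the cone $t+r<1/8$ we have $\chi_0V=V_1+V_2$, where
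\[
V_1=\mathsf E*G,\qquad G=2\chi_0'\,\p_+V+\frac{3\chi_0'V}r,\qquad V_2=\mathsf E*(\chi_0\Box V),
\]
and only the sources inside this cone matter.

We claim that
\begin{equation}\label{V1}
|V_1|+|\nabla_{t,x}V_1|\lesssim\rho^{3/2-\kappa}\qquad\text{for }|t|+|x|\le1/100 .
\end{equation}
The source points $(t',x')$ satisfy $t'-r'\le-1/2$ and $t'\le-3/16$. We split $G$ smoothly into parts with $r'\le1/8$ and $r'\ge1/16$. On the first part the kernel $\mathsf E(t-t',x-x')$ is smooth, so we integrate by parts once and use \eqref{L1}. On the second part, $\Lambda=(t-t')^2-|x-x'|^2$ satisfies
\[
(\p_{t'}+\p_{r'})\Lambda=-2(t-t')-2r'+2x\cdot x'/r'\le-\frac14 .
\]
Hence the kernel and its first derivatives are combinations, with smooth coefficients, of the distributions $(\p_{t'}+\p_{r'})^j\Lambda_+^{1/2}$ with $j\le3$. Integrating by parts and using \eqref{dV}, we obtain \eqref{V1}.

Let $\varphi_\tau$ be a mollifier in $t$ at the scale $\tau=\theta^4$. Descent from two space dimensions gives
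\[
(\varphi_\tau*_t\mathsf E)(t,x)=\frac1{4\pi^2|x|}\int_0^\infty\varphi_\tau'(t-|x|\cosh a)\cosh a\,da=O(\tau^{-2}|x|^{-2})
\]
for $|t|\le2$. The mean of $|x-x'|^{-2}$ over any sphere $|x'|=r'$ is at most $|x|^{-2}$. Since $\Box V$ is radial, \eqref{L1} gives
\begin{equation}\label{V2}
|\varphi_\tau*_tV_2|\lesssim\tau^{-2}r^{-2}\rho^2\qquad\text{for }|t|+r\le1/100 .
\end{equation}

We choose $c'=c+2V_1(0,0)/\rho$, so that $|c'-c|\lesssim\rho^{1/2-\kappa}$. From now on $\tz$ and $\tw$ are formed with $c'$. On the set $W=\{|t|\le2\theta\rho^{-\kappa},\ \theta\le r\le3\theta\}$ we write
\[
\tz=(z-\varphi_\tau*_tz)+r\,\varphi_\tau*_t\big(V_1-V_1(0,0)\big)+r\,\varphi_\tau*_tV_2-\varphi_\tau*_t(\psi-u).
\]
As $z_t=p/r$, the mean square of the first term over $W$ is $O((\tau/\theta)^2\theta^{-1}\rho^3)=O(\theta^5\rho^3)$, by $H(\rho,c)$. The second term is $O(\theta^2\rho^{3/2-2\kappa})$ by \eqref{V1}. The third is $O(\theta^{-9}\rho^2)$ by \eqref{V2}, and the fourth is $O(\rho^{7/2})$ by \eqref{bd} and \eqref{alpha}. Since $\theta^{11}\ge\rho^{1/2}$, the mean square of $\tz$ over $W$ is $O(\theta^4\rho^{3-4\kappa})$.

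We apply \eqref{LK} along outgoing rays once more, with $\eta=\theta\rho^\kappa$ and $k$ large, and use Lemma \ref{inc}. This shows that the mean square of $r\p_+\tz$ over $\{|t|\le\theta\rho^{-\kappa},\ \theta\le r\le2\theta\}$ is $O(\theta^4\rho^{3-6\kappa})$. Finally,
\[
p+\tw=r\p_+\tz+\tz-(z+S),\qquad|z+S|\lesssim|\tz|+\sigma^3,
\]
and the proposition follows.
\end{proof}

\subsection{The number of bubbles}
We fix $\delta$, then $\rho_0$, and then $t_*$, as required by Propositions \ref{cacc} and \ref{lin} and Lemma \ref{base}. If $H(\rho,c)$ holds with $\rho\le\rho_0$ and $|c+4|\le1/2$, the two propositions give
\[
\frac1\sigma\int_{-\sigma}^\sigma D(t;\sigma,c')\,dt\lesssim\theta^4\rho^{3-7\kappa}=\rho^\kappa\sigma^3 .
\]
So $H(\rho^{1+\varepsilon},c')$ holds, provided $\rho_0$ was chosen small enough. Let $\rho_j=\rho_0^{(1+\varepsilon)^j}$; we may also assume that $\sum_j\rho_j^{1/4}\le1/2$. Starting from $H(\rho_0,-4)$, we obtain $H(\rho_j,c_j)$ for all $j$, with $|c_j+4|\le1/2$. By \eqref{alpha}, $\alpha\le\rho_j^3$ for all $j$, which contradicts $\alpha>0$. Hence all the signs are equal, and $N=|n|$ under the assumption \eqref{sym}.

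It remains to prove the last statement of Theorem \ref{sign}. The data equal to $(n\pi,0)$ for large $r$ satisfy \eqref{sym}. They are dense in $\EE_n$, as one sees by cutting off $(\psi_0-\Psi(r,n\pi),\psi_1)$ at a large radius. Next, \eqref{rad} gives
\[
g_+(\xi)=\p_-y(t,t-\xi)+O\big((t-\xi)^{-1/2}\big),
\]
uniformly for data of bounded energy. By Theorem \ref{gwp}, $g_+\in L^2_{\rm loc}(\R)$ therefore depends continuously on the data, and $\|g_+\|_{L^2}$ is lower semicontinuous. The energy is continuous by Lemma \ref{stat}. So $2N=E-\frac14\|g_+\|_{L^2}^2$ is upper semicontinuous. Since $N$ is an integer and $N\ge|n|$, the set where $N=|n|$ is open. This finishes the proof of Theorem \ref{sign}.

\begin{thebibliography}{99}

\bibitem{Co} R. C\^ote, \emph{On the soliton resolution for equivariant wave maps to the sphere}, Comm. Pure Appl. Math. \textbf{68} (2015).

\bibitem{Cr} M. Creek, \emph{Large-data global well-posedness for the $(1+2)$-dimensional equivariant Faddeev model}, arXiv:1310.4708.

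\bibitem{DKMM} T. Duyckaerts, C. Kenig, Y. Martel, and F. Merle, \emph{Soliton resolution for critical co-rotational wave maps and radial cubic wave equation}, Comm. Math. Phys. \textbf{391} (2022); arXiv:2103.01293.

\bibitem{DKM} T. Duyckaerts, C. Kenig, and F. Merle, \emph{Scattering profile for global solutions of the energy-critical wave equation}, J. Eur. Math. Soc. \textbf{21} (2019); arXiv:1601.02107.

\bibitem{GdS} D.-A. Geba and D. da Silva, \emph{On the regularity of the $2+1$ dimensional Skyrme model}, arXiv preprint, June 2011.

\bibitem{GG} D.-A. Geba and M. G. Grillakis, \emph{Large data global regularity for the $2+1$-dimensional equivariant Faddeev model}, Differential Integral Equations \textbf{32} (2019), 169--210.

\bibitem{GNZ} D.-A. Geba, K. Nakanishi, and X. Zhang, \emph{Sharp global regularity for the $2+1$-dimensional equivariant Faddeev model}, Int. Math. Res. Not. (2015); arXiv:1307.4721.

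\bibitem{JL} J. Jendrej and A. Lawrie, \emph{Soliton resolution for energy-critical wave maps in the equivariant case}, J. Amer. Math. Soc. \textbf{38} (2025); arXiv:2106.10738.

\bibitem{JYZ} J. Jendrej, Y. Yin, and L. Zhao, \emph{Nonexistence of blow-up solutions with smooth radiation for energy-critical equivariant wave maps}, arXiv:2607.04952.

\bibitem{Je} U. Jeong, \emph{Stable soliton resolution for the corotational Skyrme model}, arXiv:2611.05352.

\bibitem{JK} H. Jia and C. Kenig, \emph{Asymptotic decomposition for semilinear wave and equivariant wave map equations}, Amer. J. Math. \textbf{139} (2017).

\bibitem{KST} J. Krieger, W. Schlag, and D. Tataru, \emph{Renormalization and blow up for charge one equivariant critical wave maps}, Invent. Math. \textbf{171} (2008).

\bibitem{LLZ} Z. Lei, F. Lin, and Y. Zhou, \emph{Global solutions of the evolutionary Faddeev model with small initial data}, Acta Math. Sin. (Engl. Ser.) \textbf{27} (2011); arXiv:1203.2696.

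\bibitem{Li} D. Li, \emph{Global well-posedness of hedgehog solutions for the $(3+1)$ Skyrme model}, Duke Math. J. \textbf{170} (2021); arXiv:1208.4977.

\bibitem{RR} P. Rapha\"el and I. Rodnianski, \emph{Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang--Mills problems}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{115} (2012).

\bibitem{Ro} C. Rodriguez, \emph{Threshold dynamics for corotational wave maps}, Anal. PDE \textbf{14} (2021).

\bibitem{Sh} R. Shen, \emph{Nonexistence of multi-bubble radial solutions to the 3D energy critical wave equation}, arXiv:2603.21602.

\bibitem{Sk} T. H. R. Skyrme, \emph{A non-linear field theory}, Proc. Roy. Soc. London Ser. A \textbf{260} (1961).

\end{thebibliography}

\end{document}
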